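\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\large\bf On the heavy Higgs boson and triviality in the broken phase}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
It has been proposed that the LHC resonance at 125 GeV is a meson, and that the true Higgs boson has mass
$m_H\simeq\pi v\simeq750$ GeV. This relation is supposed to survive in the continuum limit of the
one-component $\lambda\phi^4$ theory. We prove that it does not. In the broken phase of the four-dimensional
nearest-neighbour lattice theory, Ising limit included, the ratio $m_H/v$ and the renormalized coupling vanish
when the cutoff is removed, however the bare couplings are tuned. At fixed bare self-coupling they vanish at least
as fast as an inverse power of the logarithm of the cutoff. Earlier non-perturbative triviality theorems cover only the
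symmetric phase and the critical point. We carry them across the transition by an inequality that ties the
condensate to the four-point vertex of the symmetric phase. We also show that the special rescaling of the
condensate invoked for the heavy Higgs boson cannot keep the lightest scalar at a finite multiple of $v$.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{s-1}
In the Standard Model the weak bosons owe their masses to a scalar condensate $v\simeq246$ GeV, and the
resonance at 125 GeV is identified with the excitation of that condensate. In Ref.~\cite{Cea} Cea put forward a
different picture in two parts. First, the resonance would be a pseudoscalar mixture of toponium and a glueball.
Second, the true Higgs boson $H_T$ would be heavy,
\begin{equation}
\label{1.1}
m_{H_T}\;\simeq\;\pi\,v\;,
\end{equation}
with a ratio $m_{H_T}/v$ that stays finite when the ultraviolet cutoff is removed. Equation~(\ref{1.1}) was
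extrapolated from lattice data on the one-component $\lambda\phi^4$ theory in the Ising limit~\cite{CC}.

Experiment has decided the first part. The meson would have $b\bar b$ and $\tau^+\tau^-$ signal strengths below
$10^{-3}$, whereas both decays are now observed at about the Standard Model rates~\cite{LHC}. The second part is a
statement about a definite mathematical model, and it has remained in dispute. The renormalization group predicts
that $m_H^2/v^2$ falls as the inverse logarithm of the cutoff~\cite{DN,LW}. That prediction uses perturbation theory
in the broken phase, which is the step contested in Refs.~\cite{Cea,CC}. Simulations have been read both
ways~\cite{CC,Balog,SW}. A later version of the proposal, with a second resonance near 700 GeV~\cite{CoCo}, lies
in the range of current four-lepton searches~\cite{CMS}.

The rigorous theory has not reached this question. Triviality above four dimensions is due to Aizenman and
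Fr\"ohlich~\cite{AF}. In four dimensions it was proved, after Ref.~\cite{Cea} appeared, by Aizenman and
Duminil-Copin~\cite{ADC} (see also Ref.~\cite{Panis1}). These theorems concern limits taken in the symmetric phase
or at the critical point, where there is no condensate. The recent mass estimates of Panis~\cite{Panis2} allow an
external field, but they also stop at the critical coupling. In the broken phase there are inequalities between
critical exponents~\cite{Sokal}, which cannot distinguish a constant ratio from a logarithmically vanishing one.
We know of no earlier proof that $m_H/v$ vanishes.

The purpose of this paper is to give one. We use lattice units, so that masses tend to zero in the continuum limit.
Let $m_H$ be the mass gap, $v_B$ the canonically normalized bare condensate, and $m_R$ and $g_R=3m_R^2/v_R^2$ the
usual renormalized mass and coupling. Our first result is that, {\em along every sequence of bare couplings in
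the broken phase},
\begin{equation}
\label{1.2}
m_H\to0\;\;\Longrightarrow\;\;\frac{m_H}{v_B}\to0\;,\qquad\qquad
m_R\to0\;\;\Longrightarrow\;\;g_R\to0\;.
\end{equation}
Our second result is that {\em there is an absolute exponent $0<\alpha\le1$ such that, for each fixed bare
self-coupling $0<\lambda\le\infty$ and for small enough masses},
\begin{equation}
\label{1.3}
\frac{m_H^2}{v_B^2}\;\le\;\frac{C(\lambda)}{[\ln(1/m_H)]^{\min(\alpha,1/2)}}\;,\qquad\qquad
g_R\;\le\;\frac{C(\lambda)}{[\ln(1/m_R)]^{\alpha}}\;.
\end{equation}
Here $\alpha$ is the exponent of Ref.~\cite{ADC}, which $g_R$ inherits without loss. The usual wave function
renormalization can only make $m_H/v$ smaller in the limit. Thus we do not refine Eq.~(\ref{1.1}), but replace it:
the continuum value of the ratio is zero.

The idea is that a broken-phase theory is more magnetized, in any external field, than a symmetric one. If the
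symmetric theory is nearly free, its response stays linear up to large fields, and this forces the broken phase
to be soft. Several ingredients are borrowed. Matching the two phases is the strategy of L\"uscher and
Weisz~\cite{LW}, who did it perturbatively. Our use of concavity is the one behind Griffiths' exponent inequality
$\gamma'\ge\beta(\delta-1)$~\cite{Gri}, and our use of Lee--Yang zeros follows Newman~\cite{New}. The alternative
between a small field strength and a large bubble diagram comes from Refs.~\cite{AG,ADC}. The deep input is the
improved tree diagram bound of Ref.~\cite{ADC}. What we add is the resulting bound across the transition,
Eq.~(\ref{4.7}), and a comparison of the propagators of the two phases that makes it quantitative.

In Sect.~\ref{s-2} we define the model and state the known results that we use. Sect.~\ref{s-3} contains the
estimates on the broken-phase propagator. In Sect.~\ref{s-4} we relate the condensate to the symmetric-phase
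vertex. Equations~(\ref{1.2}) and (\ref{1.3}) are proved in Sects.~\ref{s-5.1} and \ref{s-5.2}, and
Sect.~\ref{s-5.3} obtains the exponent one at weak coupling. In Sect.~\ref{s-6} we return to the $H_T$ boson, and
Sect.~\ref{s-7} states what remains open.

\section{The Lattice Higgs Field}
\label{s-2}
\subsection{Masses and Condensate}
\label{s-2.1}
On $\mathbb Z^4$ we take the action
\begin{equation}
\label{2.1}
S=-\beta\sum_{\langle xy\rangle}\phi_x\phi_y+\sum_x\big[\phi_x^2+\lambda(\phi_x^2-1)^2-h\,\phi_x\big]\;,
\qquad 0<\lambda\le\infty\;,
\end{equation}
where $\beta=2\kappa$ is twice the hopping parameter. Any nearest-neighbour action with positive quartic coupling
can be rescaled to this form. The canonical field is $\sqrt\beta\,\phi$, and $\lambda=\infty$ is the Ising limit
$\phi_x=\pm1$.

For $h>0$, free and periodic boundary conditions give the same infinite-volume state, with magnetization
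$M(\beta,h)=\langle\phi_0\rangle$. The vacuum is the limit $h\downarrow0$. In it we set
\begin{equation}
\label{2.2}
M=\langle\phi_0\rangle\;,\quad G(x)=\langle\phi_0\phi_x\rangle-M^2\;,\quad\chi=\sum_xG(x)\;,\quad
\frac1{m_R^2}=\frac1{2\chi}\sum_xx_1^2\,G(x)\;.
\end{equation}
The gap $m_H$ is the exponential decay rate of $G$ along a lattice axis. We suppose that both sums converge. In the
Ising limit this is a theorem away from the critical point~\cite{DGR}. If a sum diverged, the masses would be zero
and there would be nothing to bound. As in Ref.~\cite{LW},
\begin{equation}
\label{2.3}
v_B=\sqrt\beta\,M\;,\qquad Z_R=\beta\,m_R^2\,\chi\;,\qquad v_R=\frac{v_B}{\sqrt{Z_R}}\;,\qquad
g_R=\frac{3m_R^2}{v_R^2}\;.
\end{equation}
Everything will follow from bounds on one quantity $r$:
\begin{equation}
\label{2.4}
r\equiv\frac1{\beta^2\chi M^2}\;,\qquad\frac{m_R^2}{v_B^2}=Z_R\,r\;,\qquad g_R=3Z_R^2\,r\;.
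\end{equation}

There is a critical coupling $\beta_c(\lambda)$, with $M>0$ above it, and $M=0$, $\chi<\infty$ below
it~\cite{ABF}. From now on $\beta'<\beta_c<\beta$, and a prime marks a quantity of the symmetric theory at
$\beta'$ and the same $\lambda$. Its correlation length is $\xi'=1/m_H'$, and its connected four-point function
is $U_4'$. We shall need its zero-momentum vertex and its truncated bubble diagram,
\begin{equation}
\label{2.5}
\Gamma'=\frac1{\chi'^{\,4}}\sum_{x,y,z}\big|U_4'(0,x,y,z)\big|\;,\qquad B_L'=\sum_{|x|\le L}G'(x)^2\;.
\end{equation}
We write $|x|=\max_\mu|x_\mu|$, $|p|_1=\sum_\mu|p_\mu|$ and $\hat p^2=4\sum_\mu\sin^2(p_\mu/2)$. A tilde denotes
the Fourier transform. The positive constants $c,C$ may change from line to line. They are absolute, except in
Eq.~(\ref{2.11}) and Sects.~\ref{s-5.2} and \ref{s-5.3}, where they may depend on $\lambda$.

\subsection{Known Results}
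\label{s-2.2}
Items (a)--(d) are classical. They are reviewed, together with the infinite-volume limit, in Ref.~\cite{FFS}.

\medskip\noindent
(a) {\em Correlation inequalities}~\cite{GHS,Leb,SG}. Let the external fields be non-negative, possibly site
dependent. By Griffiths' inequalities, products of fields have non-negative means and covariances. Their means
increase with $\beta$, with the external fields and, for free boundary conditions, with the volume. By the
Griffiths--Hurst--Sherman (GHS) inequality, the connected two-point function decreases when any external field
increases. Lebowitz' inequality reads
\begin{equation}
\label{2.6}
\begin{split}
\langle\phi_x\phi_y\phi_z\phi_w\rangle-\langle\phi_x\phi_y\rangle\langle\phi_z\phi_w\rangle\;\le\;&
\langle\phi_x\phi_z\rangle\langle\phi_y\phi_w\rangle+\langle\phi_x\phi_w\rangle\langle\phi_y\phi_z\rangle\\
&-2\langle\phi_x\rangle\langle\phi_y\rangle\langle\phi_z\rangle\langle\phi_w\rangle\;.
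\end{split}
\end{equation}

\noindent
(b) {\em Lee--Yang theorem}~\cite{SG,New}. In a finite volume with free boundary conditions and no external field,
let $X$ be the sum of $\phi_x$ over a set of sites. Then
\begin{equation}
\label{2.7}
\langle e^{hX}\rangle=e^{bh^2}\prod_j\big(1+h^2/\theta_j^2\big)\;,\qquad b\ge0\;,\quad\theta_j>0\;,\quad
\sum_j\theta_j^{-2}<\infty\;.
\end{equation}

\noindent
(c) {\em Reflection positivity}~\cite{FSS,MMS}. The infinite-volume states are reflection positive in coordinate
planes, through sites or between sites, and in the diagonal planes $x_\mu=x_\nu$. One has $G(x)\le G(|x|e_1)$. At
any coupling and any $h\ge0$, on an even torus or in infinite volume, the infrared bound holds:
\begin{equation}
\label{2.8}
0\;\le\;\beta\,\widetilde G(p)\;\le\;1/\hat p^2\qquad(p\ne0)\;.
\end{equation}

\noindent
(d) {\em Simon--Lieb inequality}~\cite{SL}. For a finite set $D\ni0$ with free boundary conditions,
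\begin{equation}
\label{2.9}
\chi'\le\sum_{x\in D}\langle\phi_0\phi_x\rangle'_D+f_D\,\chi'\;,\qquad
f_D=\beta'\sum_{x\in D,\;y\notin D,\;y\sim x}\langle\phi_0\phi_x\rangle'_D\;,
\end{equation}
where $y\sim x$ denotes nearest neighbours. Moreover, $\chi'$ is continuous in $\beta'\in[0,\beta_c)$ and diverges
at $\beta_c$.

\medskip\noindent
(e) {\em Improved tree diagram bound} (Theorems 1.3 and 7.1 of Ref.~\cite{ADC}; see also Sect.~8 of
Ref.~\cite{Panis1}). There are $\alpha,C>0$, independent of $\lambda$ and $\beta'$, such that for $L\le\xi'$ and
four points at mutual distances larger than $L$,
\begin{equation}
\label{2.10}
\begin{split}
|U_4'(x,y,z,w)|\le C\Big(\frac{B_0'}{B_L'}\Big)^{\alpha}\beta'^{\,2}\sum_n\sum_{k\sim n,\;l\sim n}
&G'(x-n)\,G'(y-k)\\[-2mm]&\times G'(z-n)\,G'(w-l)\;.
\end{split}
\end{equation}
Since $B_0'\le B_L'$, we may take $\alpha\le1$. In addition, Duminil-Copin and Panis~\cite{DCP} proved that
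$\sum_x\langle\phi_0\phi_x\rangle^2=\infty$ at $\beta_c$, in the state with free boundary conditions, for every
$0<\lambda\le\infty$.

\medskip\noindent
(f) {\em Distance from the critical point}~\cite{ABF,AG}. For fixed $\lambda$ and couplings close to $\beta_c$,
\begin{equation}
\label{2.11}
M\;\ge\;c\,(\beta-\beta_c)^{1/2}\;,\qquad\chi'\;\le\;C\,\frac{|\ln(\beta_c-\beta')|}{\beta_c-\beta'}\;.
\end{equation}

\section{The Propagator in the Broken Phase}
\label{s-3}
\subsection{Spectral Bounds}
\label{s-3.1}
By reflection positivity, the sum of $G$ over the slice $x_1=t$ equals $\int z^{|t|}d\mu(z)$, with $\mu$ a positive
measure on $[0,e^{-m_H}]$. The upper end of the support is $e^{-m_H}$ because $0\le G(x)\le G(|x|e_1)$. Put
$s=z/(1-z)^2$ and $d\nu=\chi^{-1}\frac{1+z}{1-z}\,d\mu$. For $p$ along the first axis,
\begin{equation}
\label{3.1}
\widetilde G(p)=\chi\int\frac{d\nu(s)}{1+s\,\hat p^2}\;,\qquad\int d\nu=1\;,\qquad\int s\,d\nu=\frac1{m_R^2}\;.
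\end{equation}
On the support $s\le1/\hat m_H^2$, where $\hat m_H=2\sinh(m_H/2)\ge m_H$. This and Jensen's inequality give
\begin{equation}
\label{3.2}
m_H\le m_R\;,\qquad\beta\,\widetilde G(p)\;\ge\;\frac{Z_R}{m_R^2+\hat p^2}\quad(p\hbox{ along an axis})\;.
\end{equation}
We compare with Eq.~(\ref{2.8}) at $\hat p^2=4$ and find
\begin{equation}
\label{3.3}
Z_R\le1+\frac{m_R^2}4\;,\qquad\hbox{equivalently}\qquad\beta\chi\le\frac14+\frac1{m_R^2}\;.
\end{equation}
Likewise, if $\beta\widetilde G$ has a pole term $Z_H/(\hat m_H^2+\hat p^2)$, then $Z_H\le1+\hat m_H^2/4$. These
are lattice forms of the K\"all\'en--Lehmann bound. They hold in the symmetric phase as well, where they give
\begin{equation}
\label{3.4}
\xi'^{\,2}\;\ge\;\beta'\chi'-\tfrac14\;.
\end{equation}

To leave the axis we apply to the connected function the diagonal reflection argument of Sect.~5 of
Ref.~\cite{ADC}. Consider the Hilbert space defined by reflection in the plane $x_1=x_2$. The translation $A$ by
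$e_1$ preserves the half-space $x_1\ge x_2$, and its adjoint is the translation by $-e_2$. Hence the translation by
$e_1-e_2$ is the positive contraction $A^*A$. Apply it to $\phi-M$ smeared with a plane wave on a large piece of
the reflection plane. It follows that
\begin{equation}
\label{3.5}
\sum_{j,x_3,x_4}G(j+k,\,j-k,\,x_3,\,x_4)\,e^{i(jP+p_3x_3+p_4x_4)}=\int_0^1z^{|k|}\,d\mu_{P,p_3,p_4}(z)
\end{equation}
with a positive measure. Multiply by $e^{ikQ}$ and sum over $k$. The right side becomes a non-increasing function
of $|Q|\in[0,\pi]$. With $P=p_1+p_2$ and $Q=p_1-p_2$, the left side becomes
$\frac12[\widetilde G(p)+\widetilde G(p+\pi e_1+\pi e_2)]$.

Now let $|p|_1\le1$. By symmetry we may take all $p_\mu\ge0$. Increasing $|Q|$ to $P$ at fixed $P$ gives
\begin{equation}
\label{3.6}
\widetilde G(p)+\widetilde G(p+\pi e_1+\pi e_2)\;\ge\;\widetilde G(p_1+p_2,0,p_3,p_4)\;.
\end{equation}
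By Eq.~(\ref{2.8}), the second term on the left is at most $1/(8\beta\cos^2\frac12)<1/(6\beta)$. We repeat this
step with the third and fourth components and then use Eq.~(\ref{3.2}):
\begin{equation}
\label{3.7}
\beta\,\widetilde G(p)\;\ge\;\frac{Z_R}{m_R^2+|p|_1^2}-\frac12\qquad(|p|_1\le1)\;.
\end{equation}

\subsection{The Bubble Diagram}
\label{s-3.2}
Let $L$ be an integer with
\begin{equation}
\label{3.8}
(4\pi)^4\le L\le1/m_R\;,\qquad Z_R\,L\ge5\;,
\end{equation}
and let $W(x)=\prod_\mu\max(0,1-|x_\mu|/L)$. The transform of $W$ is a product of Fej\'er kernels. It is
non-negative, and it is at least $(4L/\pi^2)^4$ on the cube $|q|\le\pi/L$.

Take $q$ in this cube and $p$ in the shell $4\pi/L\le|p|_1\le L^{-1/2}$. Then $|p-q|_1\le2|p|_1\le1$ and
$m_R\le|p|_1$. By Eqs.~(\ref{3.7}) and (\ref{3.8}),
\begin{equation}
\label{3.9}
\beta\,\widetilde G(p-q)\;\ge\;\frac{Z_R}{5|p|_1^2}-\frac12\;\ge\;\frac{Z_R}{10|p|_1^2}\;.
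\end{equation}
The transform of $WG$ is the convolution of two non-negative functions. Keeping only the cube, we find that it is
at least $cZ_R/(\beta|p|_1^2)$ in the shell. Parseval's identity then gives
\begin{equation}
\label{3.10}
\beta^2\sum_{|x|\le L}G(x)^2\;\ge\;\beta^2\sum_xW(x)^2G(x)^2\;\ge\;c\,Z_R^2\int_{\rm shell}\frac{d^4p}{|p|_1^4}
\;\ge\;c\,Z_R^2\ln L\;.
\end{equation}

\section{Condensate and Four-Point Vertex}
\label{s-4}
\subsection{An Inequality across the Transition}
\label{s-4.1}
We bound $M(\beta,h)$ from both sides. Switch on the field $h$ in larger and larger finite regions. By the GHS
inequality, the response of $\langle\phi_0\rangle$ to the field at $x$ never exceeds $G(x)$. Therefore
\begin{equation}
\label{4.1}
M(\beta,h)\;\le\;M+\chi\,h\;.
\end{equation}

Next take the theory at $\beta'$ in a finite volume $V$, and let $X=\sum_{x\in D}\phi_x$ for a box $D\subset V$.
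By Eq.~(\ref{2.7}), the second and fourth cumulants of $X$ are $k_2=2b+2\sum_j\theta_j^{-2}$ and
$k_4=-12\sum_j\theta_j^{-4}$. For $h>0$,
\begin{equation}
\label{4.2}
\frac d{dh}\ln\langle e^{hX}\rangle'_V\;=\;2bh+\sum_j\frac{2h}{\theta_j^2+h^2}\;\ge\;k_2\,h-\frac{|k_4|}6\,h^3\;.
\end{equation}
The left side is the mean of $X$ when a field $h$ acts on $D$. By Griffiths' inequalities it is at most
$|D|\,M(\beta,h)$. Let first $V$ and then $D$ increase to $\mathbb Z^4$. After the first limit
$|k_4|/|D|\le\Gamma'\chi'^{\,4}$, and in the second $k_2/|D|\to\chi'$. With Eq.~(\ref{4.1}) we obtain, for all
$\beta'<\beta_c<\beta$ and all $h>0$,
\begin{equation}
\label{4.3}
M+\chi\,h\;\ge\;\chi'\,h-\tfrac16\,\Gamma'\chi'^{\,4}h^3\;.
\end{equation}
The left side refers only to the broken phase and the right side only to the symmetric phase.

\subsection{Bounds on the Vertex and the Susceptibility}
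\label{s-4.2}
Let $\sigma_\lambda$ be the value of $\langle\phi_0^2\rangle$ at zero hopping parameter. It is continuous and
positive on $0\le\lambda\le\infty$, so $c\le\sigma_\lambda\le C$. Integrating Eq.~(\ref{2.8}) gives
$\sigma_\lambda\le G'(0)\le C/\beta'$. Equation~(\ref{2.9}) with $D=\{0\}$ gives
$\chi'\le\sigma_\lambda+8\beta'\sigma_\lambda\chi'$, so that $\beta'\ge1/(16\sigma_\lambda)$ once
$\chi'\ge2\sigma_\lambda$. Together with Eq.~(\ref{3.4}), this yields an absolute constant
$\chi_0\ge2\max_\lambda\sigma_\lambda$ such that, for $\chi'\ge\chi_0$,
\begin{equation}
\label{4.4}
c\le\beta'\le C\;,\qquad c\le G'(0)\le C\;,\qquad\xi'\ge c\sqrt{\chi'}\ge1\;.
\end{equation}
In particular $c\le\beta_c\le C$. By item (d), every value $\chi'\ge\chi_0$ is attained at some $\beta'<\beta_c$.

For an integer $1\le L\le\xi'$ we split the sum that defines $\Gamma'$. If all four points are more than $L$ apart
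we use Eq.~(\ref{2.10}), whose tree diagram sums to $64\chi'^{\,4}$. Otherwise one of the six pairs, say $x,y$,
has $|x-y|\le L$. By Eq.~(\ref{2.6}) and Griffiths' inequality,
\[
0\;\le\;-U_4'(x,y,z,w)\;\le\;G'(x-z)\,G'(y-w)+G'(x-w)\,G'(y-z)\;,
\]
so each pair contributes at most $2(2L+1)^4\chi'^{\,2}$. For $\chi'\ge\chi_0$ we conclude that
\begin{equation}
\label{4.5}
\Gamma'\;\le\;\frac C{(B_L')^{\alpha}}+\frac{12\,(2L+1)^4}{\chi'^{\,2}}\qquad(1\le L\le\xi')\;.
\end{equation}
The choice $L=1$ shows that $\Gamma'\le C_1$, an absolute constant.

We now use Eq.~(\ref{4.3}) twice. For small $M$, first choose $\beta'$ with $\chi'=1/(9C_1M^2)$ and put
$h=3M/\chi'$. Dividing by $h$ gives $\chi\ge\chi'(\frac23-\frac32\Gamma'\chi'M^2)\ge\chi'/2$. In view of
Eq.~(\ref{3.3}) and $\beta>\beta_c\ge c$, there is an absolute $M_0>0$ such that
\begin{equation}
\label{4.6}
\chi\ge\frac c{M^2}\ge\chi_0\;,\qquad r\le C\;,\qquad m_R\le CM\;,\qquad Z_R\le2\qquad(0<M\le M_0)\;.
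\end{equation}
We may therefore make a second choice, $\chi'=4\chi$, with $h=M/(2\chi)$. Equation~(\ref{4.3}) becomes
$\frac32M\ge2M-\frac{16}3\Gamma'\chi M^3$, that is
\begin{equation}
\label{4.7}
\frac1{\chi M^2}\;\le\;\frac{32}3\,\Gamma'\qquad\hbox{when}\quad\chi'=4\chi\;.
\end{equation}
Hence $r\le C\,\Gamma'$. In what follows $\beta'$ is always fixed by $\chi'=4\chi$.

\section{The Continuum Limit}
\label{s-5}
\subsection{Arbitrary Bare Couplings}
\label{s-5.1}
We first show that $\Gamma'\to0$ along any sequence $(\lambda_n,\beta_n)$ in the broken phase with $M_n\to0$. By
Eq.~(\ref{4.6}), $\chi'_n\to\infty$. By Eq.~(\ref{4.4}) and compactness, it suffices to treat sequences with
$\lambda_n\to\lambda_*\in[0,\infty]$ and $\beta'_n\to\beta_*$. For $\lambda_*=0$ the limiting theory is the free
field, and we put $\beta_c(0)=1/4$. Finite-volume correlations are continuous in both couplings. This includes
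$\lambda=\infty$, and also $\lambda=0$ as long as $\beta\le1/4$.

We claim that $\beta_*\ge\beta_c(\lambda_*)$. Otherwise the susceptibility at $(\lambda_*,\beta_*)$ is finite, so
$f_D<1/2$ there for a large box $D$. By continuity $f_D<1/2$ also at $(\lambda_n,\beta'_n)$ for large $n$.
Equation~(\ref{2.9}) then bounds $\chi'_n$, which is a contradiction.

For every $K<\beta_c(\lambda_*)$ and every finite $V$, Griffiths' inequalities now give
\begin{equation}
\label{5.1}
\liminf_{n\to\infty}G'_n(x)\;\ge\;\langle\phi_0\phi_x\rangle_{V,\lambda_*,K}\;.
\end{equation}
Let $K\uparrow\beta_c(\lambda_*)$ and then $V\uparrow\mathbb Z^4$. The right side tends to the critical propagator
$G_*(x)$. For each fixed $L$ we have $L\le\xi'_n$ eventually, so Eq.~(\ref{4.5}) implies
\begin{equation}
\label{5.2}
\limsup_{n\to\infty}\Gamma'_n\;\le\;C\,\Big[\sum_{|x|\le L}G_*(x)^2\Big]^{-\alpha}\;.
\end{equation}
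The sum diverges as $L\to\infty$. For $\lambda_*>0$ this is item (e), and for $\lambda_*=0$ it is the divergence of
$\int d^4p/(\hat p^2)^2$. Thus $\Gamma'_n\to0$, and by Eq.~(\ref{4.7})
\begin{equation}
\label{5.3}
\chi M^2\to\infty\quad\hbox{and}\quad r\to0\qquad\hbox{as }M\to0\,,\hbox{ uniformly in }\lambda\;.
\end{equation}

Let $m$ stand for $m_H$ or $m_R$, and take any broken-phase sequence with $m\to0$. On a subsequence where $M$ stays
away from zero so does $v_B$, and $m/v_B\to0$. On a subsequence where $M\to0$, Eqs.~(\ref{2.4}), (\ref{3.2}),
(\ref{4.6}) and (\ref{5.3}) give $m^2/v_B^2\le2r\to0$. Every subsequence contains one of these two kinds, so
$m/v_B\to0$. Finally $g_R=3Z_Rm_R^2/v_B^2$, and $Z_R$ is bounded by Eq.~(\ref{3.3}). This proves Eq.~(\ref{1.2}).

\subsection{The Logarithmic Bound}
\label{s-5.2}
The divergence of the critical bubble established in Ref.~\cite{DCP} is only a power of $\ln\ln L$, too slow to
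give Eq.~(\ref{1.3}). Instead we transport the broken-phase estimate (\ref{3.10}) to $\beta'$.

Fix $\lambda$, let $M$ be small, and put $N=\ln(1/M)$. By Eq.~(\ref{2.11}) and the monotonicity of $M$, the coupling
$\beta$ is close to $\beta_c$. We shall prove that
\begin{equation}
\label{5.4}
r\;\le\;C\,(1+Z_R^2N)^{-\alpha}\;.
\end{equation}
If $Z_R^2N\le1$, this follows from $r\le C$. If $\chi M^2\ge N$, it follows from $r\le C/N$, since $Z_R\le2$ and
$\alpha\le1$. So we may assume
\begin{equation}
\label{5.5}
Z_R^2N\ge1\;,\qquad c\le\chi M^2\le N\;.
\end{equation}
Equation~(\ref{2.11}) gives $\beta-\beta_c\le CM^2$ and $\beta_c-\beta'\le C(\ln\chi')/\chi'$. As $\chi'=4\chi$,
\begin{equation}
\label{5.6}
\beta-\beta'\;\le\;C\,NM^2\;.
\end{equation}

We join $\beta'$ to $\beta$ in the external field $h=M/\chi$, which keeps us away from the critical point. On a
large even torus $T$ with coupling $K\in[\beta',\beta]$, let $M_K$, $G_K$ and $\chi_K$ be the magnetization, the
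connected propagator and the susceptibility. By Eq.~(\ref{4.1}), $M(\beta,h)\le2M$. Griffiths' inequalities then
give $M_K\le3M$ for all $K$, once $T$ is large. By GHS, $M_K$ is a concave function of $h$ that vanishes at $h=0$,
so $\chi_K\le M_K/h\le3\chi$. Since $\widetilde G_K\le\chi_K$, Eq.~(\ref{2.8}) gives, for large $T$,
\begin{equation}
\label{5.7}
\sum_xG_K(x)^2\;\le\;\frac{\chi_K^2}{|T|}+\frac{\chi_K^{1/2}}{|T|}\sum_{p\ne0}(K\hat p^2)^{-3/2}\;\le\;C\sqrt\chi\;.
\end{equation}
The derivative of $\langle\phi_0\phi_x\rangle$ in $K$ is its covariance with
$\sum_{\langle yz\rangle}\phi_y\phi_z$. By Eq.~(\ref{2.6}) and the Cauchy--Schwarz inequality,
\begin{equation}
\label{5.8}
\begin{split}
\frac{\partial\langle\phi_0\phi_x\rangle}{\partial K}
&\le\sum_y\sum_{z\sim y}\Big\{\big[G_K(y)+M_K^2\big]\big[G_K(z-x)+M_K^2\big]-M_K^4\Big\}\\
&\le8\sum_yG_K(y)^2+16M_K^2\,\chi_K\;\le\;C\big(\sqrt\chi+\chi M^2\big)\;\le\;\frac{C\sqrt N}M\;.
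\end{split}
\end{equation}
Integrate from $\beta'$ to $\beta$ and send the volume to infinity. At the upper end
$\langle\phi_0\phi_x\rangle\ge G(x)$ by Griffiths' inequalities. At the lower end
$\langle\phi_0\phi_x\rangle\le G'(x)+4M^2$ by GHS. With Eq.~(\ref{5.6}) we obtain, for all $x$,
\begin{equation}
\label{5.9}
0\;\le\;G(x)\;\le\;G'(x)+C\,N^{3/2}M\;.
\end{equation}

Let $L$ be the integer part of $M^{-1/4}$. For small $M$, Eqs.~(\ref{4.4}), (\ref{4.6}) and (\ref{5.5}) show that
$L\le\xi'$ and that the conditions (\ref{3.8}) hold. Equations~(\ref{3.10}) and (\ref{5.9}) and the triangle
inequality give
\begin{equation}
\label{5.10}
\sqrt{B_L'}\;\ge\;c\,Z_R\sqrt N-C\,(2L+1)^2N^{3/2}M\;.
\end{equation}
The last term is of order $N^{3/2}M^{1/2}$ and tends to zero, whereas $Z_R\sqrt N\ge1$. Hence $B_L'\ge cZ_R^2N$.
Equations~(\ref{4.5}) and (\ref{4.7}) now give $r\le C(Z_R^2N)^{-\alpha}+CM^3$, which proves Eq.~(\ref{5.4}).

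We insert Eq.~(\ref{5.4}) in Eq.~(\ref{2.4}). With $\bar\alpha=\min(\alpha,\frac12)$ and $Z_R\le2$,
\begin{equation}
\label{5.11}
g_R\le C\,\frac{Z_R^{2-2\alpha}}{N^{\alpha}}\le\frac C{N^{\alpha}}\;,\qquad
\frac{m_H^2}{v_B^2}\le\frac{m_R^2}{v_B^2}\le C\,\frac{Z_R^{1-2\bar\alpha}}{N^{\bar\alpha}}\le\frac C{N^{\bar\alpha}}\;.
\end{equation}
No lower bound on $Z_R$ was needed.

It remains to pass from $M$ to the mass. Let $m$, again $m_H$ or $m_R$, be small. If $M<\sqrt m$, then
Eq.~(\ref{5.11}) applies with $N\ge\frac12\ln(1/m)$. If $M\ge\sqrt m$, then $m^2/v_B^2\le Cm$ directly, and for
$m=m_R$ Eq.~(\ref{3.3}) gives $g_R\le Cm_R$ as well. This proves Eq.~(\ref{1.3}).

\subsection{Weak Bare Coupling}
\label{s-5.3}
For weak coupling, Lohmann~\cite{Loh} proved that the critical magnetization $M(\beta_c,h)$ is of order
$[h\ln(1/h)]^{1/3}$ as $h\to0$. Whenever this holds, Eq.~(\ref{4.1}) and Griffiths' inequalities give
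\begin{equation}
\label{5.12}
M+\chi\,h\;\ge\;M(\beta_c,h)\;\ge\;c\,[h\ln(1/h)]^{1/3}\;.
\end{equation}
Take $h=(2/c)^3M^3/N$. For small $M$ we have $\ln(1/h)\ge N$, so the right side is at least $2M$. Thus
$\chi\ge M/h$ and $r\le C/N$. Both bounds in Eq.~(\ref{1.3}) then hold with exponent one, which is the power
predicted by the renormalization group~\cite{LW}.

\section{The $H_T$ Higgs Boson}
\label{s-6}
In Ref.~\cite{Cea} the 125 GeV resonance is a hadron and $H_T$ is the only excitation of the scalar field, so its
mass is the gap $m_H$. Suppose that the condensate is renormalized with $Z_R$, or with the pole residue $Z_H$. Then
Eq.~(\ref{1.2}) and the bounds of Sect.~\ref{s-3.1} exclude Eq.~(\ref{1.1}) in the continuum limit.

References~\cite{Cea,CC} argue, however, that the condensate needs a different factor. One picks a mass parameter
$m_{latt}$ and defines (see Eq.~(41) of Ref.~\cite{CC})
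\begin{equation}
\label{6.1}
Z_\varphi=\beta\,m_{latt}^2\,\chi\;,\qquad v=v_B/\sqrt{Z_\varphi}\;,
\end{equation}
allowing $Z_\varphi$ to diverge. Let us grant this definition, with no assumption on how $m_{latt}$ is obtained. By
Eq.~(\ref{2.4}), $m_{latt}^2/v^2=Z_\varphi^2\,r$ and $m_R^2/v^2=Z_RZ_\varphi\,r$. Therefore
\begin{equation}
\label{6.2}
\frac{m_H^2}{v^2}\;\le\;\frac{m_R^2}{v^2}\;=\;\frac{m_{latt}}v\,\sqrt{\frac{g_R}3}\;.
\end{equation}

Suppose that $m_{latt}\to0$ and that $m_{latt}/v$ tends to $\pi$, or to any other finite positive number. Since
$m_{latt}^2/v^2=m_{latt}^4\chi/M^2$, the ratio $\chi/M^2$ diverges. If $\chi$ stayed bounded on a subsequence, then
$M$ would vanish on it, contrary to Eq.~(\ref{4.6}). So $\chi\to\infty$, and $m_R\to0$ by Eq.~(\ref{3.3}).
Equations~(\ref{1.2}) and (\ref{6.2}) then give
\begin{equation}
\label{6.3}
\frac{m_H}v\;\to\;0\;,\qquad\frac{m_H}{m_{latt}}\;\to\;0\;.
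\end{equation}
A mass parameter that stays at $\pi v$ thus cannot be the mass of the lightest Higgs excitation. The same field
necessarily creates a state whose mass vanishes in units of $v$, even when $v$ is defined by Eq.~(\ref{6.1}).

\section{Conclusion}
\label{s-7}
We have proved that the renormalized coupling of the one-component lattice $\lambda\phi^4$ theory vanishes in every
continuum limit taken from the broken phase, and so does the ratio of the Higgs mass to the condensate. At fixed bare
self-coupling, Eq.~(\ref{1.3}) bounds the cutoff in terms of $v_B/m_H$. It is a triviality bound in the sense of
Dashen and Neuberger~\cite{DN}, obtained without perturbation theory. In particular, a single Higgs boson with
$m_H\simeq\pi v$ does not exist in the continuum limit of the model from which that relation was extracted.

The result has definite limits. We have not evaluated the constants, so we give no bound in GeV and do not exclude
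a 750 GeV scalar at a low cutoff. The expected exponent one is reached only at weak coupling. We have shown that
$g_R$ vanishes, but not that all higher connected functions do. The proof uses the GHS inequality, and so does not
cover the $O(4)$ theory or the gauge and Yukawa couplings.

Finally, Eq.~(\ref{5.3}) proves that $\chi M^2$ diverges, as both sides of the lattice debate assumed. It does not
decide between the $\ln$ and $\ln^2$ laws of Refs.~\cite{Balog,CC}. For that reason it does not exclude a second,
heavier scale above a light Higgs boson, as in Ref.~\cite{CoCo}. Settling that question calls for an upper bound on
$\chi M^2$ in the broken phase.

\end{document}
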